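# Operator splitting with adaptive step sizes converges in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known global iteration bounds for Douglas–Rachford splitting, ADMM and three operator splitting are polynomial in $1/\varepsilon$ or in a condition number of the problem. We show that both dependences disappear when each term of the objective has its own adaptive step size. Consider any block-separable convex problem in $n$ variables with linear constraints, and assume only that a primal–dual solution exists. The restarted, anchored Peaceman–Rachford method with a simple secant rule for the step sizes reaches relative accuracy $\varepsilon$ in $n^{3/2}\operatorname{polylog}(n/\varepsilon)$ iterations. A second rule gives global linear convergence at a rate depending only on the dimension. For scalar blocks it needs $O(n^2\log(2n)\log(1/\varepsilon))$ iterations and changes the step sizes only $O(\log(1/\varepsilon))$ times. All constants are absolute. No strong convexity, smoothness, error bound, strict feasibility or barrier function is assumed.

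## 1. Introduction

### 1.1 The problem

Let $\mathbb R^n=\mathbb R^{d_1}\times\dots\times\mathbb R^{d_m}$ and $d=\max_i d_i$. Let each $h_i$ be a closed proper convex function on $\mathbb R^{d_i}$, and let $V\subseteq\mathbb R^n$ be a linear subspace. We consider

$$
\min_{x\in V}\ h(x),\qquad h(x)=\sum_{i=1}^m h_i(x_i). \tag{P}
$$

Our only assumption is that there is a *KKT pair*, meaning $x^*\in V$ and $u^*\in V^\perp$ with $u^*\in\partial h(x^*)$. Let $R$ be the least Euclidean norm of such a pair. This is the distance from our starting point, the origin, to the primal–dual solution set.

Call $(a,b)$ a *graph point* if $b\in\partial h(a)$. An **$\varepsilon$-solution** is a graph point with

$$
\operatorname{dist}(a,V)\le\varepsilon R,\qquad \operatorname{dist}(b,V^\perp)\le\varepsilon R,\qquad |h(a)-h(x^*)|\le\varepsilon R^2 .
$$

A *step size* is a block-diagonal positive definite matrix $\Gamma$. When $d=1$ it is one positive number per term. A splitting method accesses (P) through

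$$
\operatorname{prox}_h^\Gamma(y)=\arg\min_a\Big\{h(a)+\tfrac12(a-y)^\top\Gamma^{-1}(a-y)\Big\},
$$

which separates over the blocks, and through the projection $\Pi_\Gamma$ onto $V$ in the same metric. One *iteration* below uses one proximal evaluation and at most two projections.

Every problem $\min_\xi\sum_i h_i(M_i\xi)$ has the form (P), with $V=\{(M_1\xi,\dots,M_m\xi)\}$. The projection is then the usual least-squares step of ADMM. The three operator problem $\min f+g+h$ is the case of three blocks with $M_i=I$.

The case $d=1$ already contains linear and convex quadratic programming. It also contains least-squares and logistic regression with any combination of $\ell_1$, anisotropic total variation, trend filtering, isotonic, nearly isotonic and doubly stochastic terms. For the overlapping group lasso, $d$ is the largest group size.

### 1.2 Previous results

Pedregosa and Gidel [1] gave an adaptive step size for the three operator splitting of Davis and Yin [2]. They proved an $O(1/k)$ rate in general, and a linear rate when the smooth term is strongly convex and one proximal term is smooth. They left open the problem of obtaining linear convergence without these assumptions. To my knowledge, the best guarantees now available for splitting methods are the following.

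* **Without regularity.** Halpern's anchored iteration reaches residual $\varepsilon R$ in $O(1/\varepsilon)$ steps [3,4]. This is optimal for black-box nonexpansive maps in high dimension [5].
* **With strong convexity and smoothness.** Optimally tuned Douglas–Rachford splitting takes $O(\sqrt\kappa\log(1/\varepsilon))$ steps, where $\kappa$ is the condition number in the chosen metric. This is tight [6].
* **With an error bound.** Convergence is linear, with an iteration bound polynomial in a Hoffman, sharpness or circuit imbalance constant [7,8,9]. Even for linear programs, these constants can be exponential in the input size.
* **With adaptive step sizes.** Residual balancing, spectral rules and per-constraint rules [10,11,12,13] are widely used, but are not known to improve these worst-case bounds. Zhang, Gao and Udell [14] learn a matrix scaling online when one term is smooth, and compare with the best fixed scaling in hindsight.

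No fixed step size gives linear convergence in general. For $V=\mathbb R$ and $h(x)=(x-1)^4$, Douglas–Rachford splitting is the proximal point method, and its error has order $k^{-1/2}$ for every fixed step.

Good metrics are known to come from barrier functions. Xiong and Freund [15] show that rescaling by a central-path Hessian improves restarted PDHG on conic programs. Berk Pereira and Goulart [16] relate a curvature-matched splitting step on a barrier problem to a Newton step.

Bounds polynomial in $n$ and $\log(1/\varepsilon)$ are known for other kinds of algorithm. These include cutting-plane methods, interior-point methods [17], rescaled perceptron and projection methods for conic feasibility [18,19,20], and Chubanov's descent method for separable problems [21].

### 1.3 New results

Both of our algorithms restart the anchored Peaceman–Rachford iteration, and change $\Gamma$ only at restarts. To obtain an $\varepsilon$-solution we apply them to a slight perturbation of $h$, whose proximal map costs one proximal evaluation of $h$ (Section 5). The resulting methods are deterministic, and their only parameter is $\varepsilon\in(0,\tfrac12]$.

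**Theorem 1 (secant rule).** *Suppose (P) has a KKT pair, and put $\ell=\log(2n/\varepsilon)$. Algorithm A yields an $\varepsilon$-solution in*

$$
O\big(n^{3/2}\,\ell^{5/2}\log(2n\ell)\big)
$$

*iterations, with $O(n\ell)$ changes of step size.*

**Theorem 2 (linear convergence).** *Suppose (P) has a KKT pair. Algorithm B yields an $\varepsilon$-solution in $O(T\log(1/\varepsilon))$ iterations, with $O(\log(1/\varepsilon))$ changes of step size, where*

$$
T=n^2\log(2n)\ \text{ if } d=1,\qquad T=d^{3/2}n^2\log^{5/2}(2n)\ \text{ otherwise}.
$$

The implied constants do not depend on $h$ or $V$. As far as I know, these are the first bounds for a splitting method that are polynomial in $n$ and $\log(1/\varepsilon)$ alone, even for linear programming. For a solvable rational linear or convex quadratic program, $\log R$ is polynomial in the input size. The methods therefore reach absolute accuracy $2^{-k}$ in a number of arithmetic operations polynomial in $k$ and the input size.

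**Scope.** Theorem 2 gives the linear convergence sought in [1], but for a different splitting method. It has one step size per block, and it accesses the smooth term through its proximal map. For a separable loss, that map solves one scalar equation per sample. For $d>1$ we need proximal maps in a matrix metric, which is cheap for small blocks but can be expensive for large ones, such as a nuclear norm. Arithmetic is exact and the constants are not optimized. Where a good barrier is available, interior-point methods still have better iteration bounds.

**Idea.** If splitting stalls, the iterates travel far while their residuals stay small. The set of approximate solutions is then long in some direction. Convexity prevents a block from being long in the same direction in both the primal and the dual (Lemma 4). So a stall tells us which way to move the step size.

The alternation between a first-order routine and a rescaling, and the use of a determinant to count rescalings, follow [18,19,20]. The secant rule resembles AdaGrad [22] and the primal weight update of PDLP [23]. Its matrix form uses the Nesterov–Todd scaling equation [24]. Restarted anchored Peaceman–Rachford splitting underlies the solver HPR-LP [25].

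## 2. Two lemmas

For a pair of vectors write $\|(p,q)\|_\Gamma^2=p^\top\Gamma^{-1}p+q^\top\Gamma q$. We use two changes of coordinates.

**Scaling.** Multiply primal vectors by $\Gamma^{-1/2}$ and dual vectors by $\Gamma^{1/2}$. This preserves the block structure and primal–dual inner products, and turns the step size into $I$.

**Centering.** Given a KKT pair, subtract $x^*$ from primal points and $u^*$ from dual points, and replace $h_i$ by $h_i(x_i^*+\cdot)-h_i(x_i^*)-\langle u_i^*,\cdot\rangle$. This preserves $V$, $V^\perp$ and all differences of points. It is used only in the analysis. After centering,

$$
h_i\ge0,\quad h_i^*\ge0,\quad h_i(0)=h_i^*(0)=0,\quad h_i(a_i)+h_i^*(b_i)=\langle a_i,b_i\rangle\ \text{ at graph points}. \tag{1}
$$

### 2.1 The inner iteration

Fix a step size $\Gamma$, a number $N\ge1$ and an *anchor* $(x,u)\in V\times V^\perp$. Put $\lambda=2/(N+1)$ and $y_0=x+\Gamma u$. The routine $\mathrm{PR}(\Gamma,N;x,u)$ computes, for $k=0,1,\dots$,

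$$
a'=\operatorname{prox}_h^\Gamma(y_k),\qquad b'=\Gamma^{-1}(y_k-a'),\qquad
y_{k+1}=\lambda y_0+(1-\lambda)(2\Pi_\Gamma-I)(2a'-y_k).
$$

Each $(a',b')$ is a graph point. Its nearest point in $V\times V^\perp$ in the norm $\|\cdot\|_\Gamma$ is

$$
x'=\Pi_\Gamma a',\qquad u'=b'-\Gamma^{-1}\Pi_\Gamma\Gamma b'.
$$

Define the *residual* $(p',q')=(a'-x',\,b'-u')$ and the *defect*

$$
e=(e_x,e_u)=\big(x'+N\Gamma q'-x,\ \ u'+N\Gamma^{-1}p'-u\big). \tag{2}
$$

Since $p'\in\Gamma V^\perp$ and $q'\in\Gamma^{-1}V$, we have $\langle p',q'\rangle=0$. Also $\langle x',u'\rangle=0$, so

$$
\langle a',b'\rangle=\langle x',q'\rangle+\langle p',u'\rangle. \tag{3}
$$

Equations (2) and (3) remain valid after centering.

**Lemma 3.** *For every graph point $(a,b)$, the defect at step $k$ satisfies*

$$
\|e\|_\Gamma\le N\exp(-k/N)\,\|(a-x,\,b-u)\|_\Gamma .
$$

*Proof.* Scale so that $\Gamma=I$. The map $\mathcal T=(2\Pi-I)(2\operatorname{prox}_h-I)$ is nonexpansive. We have

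$$
y_k=x'+u'+p'+q',\qquad \mathcal Ty_k=x'+u'-p'-q'.
$$

Since $2-\lambda=\lambda N$, this gives $y_k-y_{k+1}=\lambda(e_x+e_u)$, with $e_x\in V$ and $e_u\in V^\perp$. The iteration contracts by the factor $1-\lambda$. Hence

$$
\|e\|=\lambda^{-1}\|y_k-y_{k+1}\|\le\lambda^{-1}(1-\lambda)^{k+1}\|y_0-\mathcal Ty_0\|.
$$

Put $p=a-x$ and $q=b-u$. Then $a+b=y_0+p+q$ and $\mathcal T(a+b)=y_0+(2\Pi-I)(p-q)$. Therefore

$$
\|y_0-\mathcal Ty_0\|\le\|p-q\|+\|p+q\|\le2\|(p,q)\|.
$$

Finally, $2(1-\lambda)/\lambda=N-1$ and $\lambda\ge1/N$. ∎

### 2.2 A primal–dual width inequality

**Lemma 4.** *In centered coordinates, for all $a,b\in\mathbb R^n$,*

$$
\sum_i|\langle a_i,b_i\rangle|\le 2h(a)+2h^*(b)+|\langle a,b\rangle| .
$$

*Proof.* By the Fenchel–Young inequality and (1), the positive part of $\langle a_i,b_i\rangle$ is at most $h_i(a_i)+h_i^*(b_i)$. Apply $|t|=2\max(t,0)-t$ and sum over $i$. ∎

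Here $a$ and $b$ may come from different iterates. If $a$ is near $V$ and $b$ is near $V^\perp$, then $\langle a,b\rangle$ is small. For near-optimal $a$ and $b$, the lemma turns this single relation into near-orthogonality in every block.

## 3. The secant rule

The algorithm keeps a graph point $(a,b)$, an anchor $(x,u)$, and two block-diagonal positive definite matrices $P,Q$. These matrices are tolerances for the primal and dual residuals, and define the norm

$$
|(p,q)|^2=p^\top P^{-1}p+q^\top Q^{-1}q .
$$

Write $\operatorname{bd}(M)$ for the block-diagonal part of a matrix $M$, and put $N_j=200\sqrt{j+4}\,\ln(j+4)$.

> **Algorithm A.** Set $x=u=0$, $a=\operatorname{prox}_h^I(0)$, $b=-a$ and $r=\|(a,b)\|$. If $r=0$, stop, since the origin is a KKT pair. Otherwise set $P=Q=r^2I$ and $S=F=0$, and repeat:
>
> 1. Let $\Gamma$ be the positive definite solution of $\Gamma Q\Gamma=P$.
> 2. Run $\mathrm{PR}(\Gamma,N_F;x,u)$ until $|e|\le1$. Put $\sigma=|(p',q')|$.
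> 3. If $\sigma\le\frac12$, **accept**: replace $(a,b,x,u)$ by $(a',b',x',u')$, divide $P$ and $Q$ by $4$, and increase $S$ by one.
> 4. Otherwise **reject**: keep $(a,b,x,u)$ and increase $F$ by one. With $\Delta a=a'-a$, $\Delta b=b'-b$ and $D=|(\Delta a,\Delta b)|$, set
> $$P\leftarrow P+\operatorname{bd}(\Delta a\,\Delta a^\top)/D^2,\qquad Q\leftarrow Q+\operatorname{bd}(\Delta b\,\Delta b^\top)/D^2 .$$

For $d=1$ the step sizes are $\gamma_i=\sqrt{P_i/Q_i}$, the ratio of accumulated primal movement to accumulated dual movement in coordinate $i$.

Call $h$ *$\mu$-regular*, for $0<\mu\le1$, if both $h$ and $h^*$ are $\mu$-strongly convex. The algorithm does not use $\mu$. The next bound depends on $\mu$ only through $\log(1/\mu)$, which will let us remove the assumption in Section 5.

**Proposition 5.** *Let $h$ be $\mu$-regular. Throughout Algorithm A,*

$$
\|(a-x^*,\,b-u^*)\|^2\le\frac{400\,n\,r^2}{\mu^2}\,2^{-S},\qquad
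F\le2n\Big(S+\log_2\frac{200}{\mu^2}\Big). \tag{4}
$$

*The first $S$ acceptances take $O(n^{3/2}\ell^{5/2}\log(2n\ell))$ iterations in total, where $\ell=S+\log_2(2n/\mu)$.*

*Proof.* Center at the KKT pair, so that $h,h^*\ge\frac\mu2\|\cdot\|^2$. For the current state define

$$
\tau=4^{-S}r^2,\qquad \eta=200\,n\,r^2\,2^{-S}/\mu .
$$

Note that $n\tau\le\mu\eta/200$. Let $\mathcal E_P=\{p:p^\top P^{-1}p\le1\}$, define $\mathcal E_Q$ likewise, and put

$$
\mathcal A=\{v\in V+\mathcal E_P:\ h(v)\le\eta\},\qquad
\mathcal B=\{w\in V^\perp+\mathcal E_Q:\ h^*(w)\le\eta\}.
$$

These sets of approximate primal and dual solutions are convex and contain $0$. Their elements have squared norm at most $2\eta/\mu$.

We prove the following invariant by induction over passes through the loop.

**Invariant.** The residual $(p,q)=(a-x,b-u)$ satisfies $|(p,q)|\le1$. Moreover,

$$
P=\tau I+\sum_{j<F}\kappa_j^2\operatorname{bd}(\alpha_j\alpha_j^\top),\qquad
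Q=\tau I+\sum_{j<F}\kappa_j^2\operatorname{bd}(\beta_j\beta_j^\top) \tag{5}
$$

for some $\alpha_j\in\mathcal A-\mathcal A$, $\beta_j\in\mathcal B-\mathcal B$ and $0<\kappa_j\le4/N_j$.

The invariant holds initially. Assume it holds at the start of a pass. By the choice of $N_j$,

$$
\sum_j\kappa_j^2\le\frac1{2500}\sum_{k\ge4}\frac1{k\ln^2k}\le\frac1{50^2}.
$$

It follows from (5) that

$$
\operatorname{tr}P,\ \operatorname{tr}Q\ \le\ n\tau+\frac{8\eta}{2500\,\mu}\ \le\ \frac\eta\mu . \tag{6}
$$

**Step 1: tolerated residuals have small effect.** Define the finite number

$$
Z=\max\Big\{\sup_{v\in\mathcal A}\sqrt{v^\top Qv},\ \ \sup_{w\in\mathcal B}\sqrt{w^\top Pw},\ \ \sqrt{\operatorname{tr}PQ}\Big\}.
$$

For $v\in\mathcal A$, $w\in\mathcal B$, $\hat p\in\mathcal E_P$ and $\hat q\in\mathcal E_Q$, Cauchy–Schwarz gives

$$
|\langle v,\hat q\rangle|,\quad|\langle\hat p,w\rangle|,\quad|\langle\hat p,\hat q\rangle|\ \le\ Z. \tag{7}
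$$

We claim that $3Z<\eta$.

Given $v\in\mathcal A$ and $w\in\mathcal B$, choose $\hat p\in\mathcal E_P$ and $\hat q\in\mathcal E_Q$ with $v-\hat p\in V$ and $w-\hat q\in V^\perp$. Expanding $\langle v-\hat p,w-\hat q\rangle=0$ gives $|\langle v,w\rangle|\le3Z$. By Lemma 4,

$$
\sum_i|\langle v_i,w_i\rangle|\le4\eta+3Z.
$$

Each $\alpha_j$ is a difference of two elements of $\mathcal A$. So (5) gives

$$
w^\top Pw=\tau\|w\|^2+\sum_j\kappa_j^2\sum_i\langle(\alpha_j)_i,w_i\rangle^2
\le\frac{\eta^2}{100}+\Big(\frac{2(4\eta+3Z)}{50}\Big)^2 .
$$

The same bound holds for $v^\top Qv$. Since $Q$ is block diagonal, (5) and (6) also give

$$
\operatorname{tr}PQ=\tau\operatorname{tr}Q+\sum_j\kappa_j^2\,\alpha_j^\top Q\alpha_j\le\frac{\eta^2}{200}+\Big(\frac{2Z}{50}\Big)^2 .
$$

Taking square roots, $Z\le0.26\,\eta+0.12\,Z$. This proves the claim.

**Step 2: the current point lies in $\mathcal A\times\mathcal B$.** Let $s$ be the largest number in $(0,1]$ with $s\langle a,b\rangle\le\eta$. By (1) and convexity, $sa\in\mathcal A$ and $sb\in\mathcal B$. From $\langle a-p,b-q\rangle=0$ and (7),

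$$
s\langle a,b\rangle=\langle p,sb\rangle+\langle sa,q\rangle-s\langle p,q\rangle\le3Z<\eta .
$$

The strict inequality forces $s=1$. Thus $a\in\mathcal A$, $b\in\mathcal B$, and

$$
\tfrac\mu2\|(a,b)\|^2\le\langle a,b\rangle\le\eta.
$$

This is the first bound in (4).

**Step 3: the inner run terminates.** Write $N=N_F$. The matrix $M=\Gamma^{1/2}Q\Gamma^{1/2}=\Gamma^{-1/2}P\Gamma^{-1/2}$ has square similar to $PQ$. Since $P,Q\succeq\tau I$ and $\operatorname{tr}PQ\le\eta^2$, the eigenvalues of $M$ lie in $[\tau,\eta]$. Consequently

$$
\tau|\cdot|^2\le\|\cdot\|_\Gamma^2\le\eta|\cdot|^2.
$$

By Lemma 3, the test $|e|\le1$ is met as soon as

$$
k\ge N\ln\big(N\sqrt{\eta/\tau}\,\big),\qquad\text{where }\ \eta/\tau=200\,n\,2^S/\mu. \tag{8}
$$

**Step 4: acceptance preserves the invariant.** The norm $|\cdot|$ doubles, so the new residual has norm $2\sigma\le1$. The number $\eta$ and both ellipsoids are halved. By convexity and (1), the new sets $\mathcal A,\mathcal B$ contain one half of the old ones. So (5) holds with $\alpha_j/2$ and $\beta_j/2$.

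**Step 5: rejection preserves the invariant.** Now $\sigma>\frac12$. Put $t=1/(2\sigma)<1$. By (2), (3), Step 2 and (7),

$$
\begin{aligned}
\langle a',b'\rangle
&=\langle x+e_x,q'\rangle+\langle p',u+e_u\rangle-N\|(p',q')\|_\Gamma^2\\
&\le\langle a-p+e_x,\,q'\rangle+\langle p',\,b-q+e_u\rangle\ \le\ 6Z\sigma .
\end{aligned}
$$

Thus $t\langle a',b'\rangle\le\eta$. Also $|t(p',q')|=\frac12$. By (1) and convexity, $ta'\in\mathcal A$ and $tb'\in\mathcal B$. Since $ta\in\mathcal A$ and $tb\in\mathcal B$ as well,

$$
\alpha_F:=t\,\Delta a\in\mathcal A-\mathcal A,\qquad \beta_F:=t\,\Delta b\in\mathcal B-\mathcal B .
$$

The equation $\Gamma Q\Gamma=P$ implies $|(\Gamma q',\Gamma^{-1}p')|=|(p',q')|=\sigma$. So (2) gives $|(x'-x,u'-u)|\ge N\sigma-1$. Accounting for the old and new residuals,

$$
D\ge N\sigma-1-\sigma-1\ge(N-5)\sigma\ge N\sigma/2 .
$$

The update therefore has the form (5) with $\kappa_F=1/(tD)\le4/N$. It increases $P$ and $Q$, so $\mathcal A$ and $\mathcal B$ can only grow and $|(p,q)|$ can only decrease. This completes the induction.

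**Step 6: counting.** Let $\Phi=\det(P/\tau)\det(Q/\tau)$. It starts at $1$ and is unchanged by an acceptance. A rejection multiplies it by

$$
\prod_i\Big(1+\frac{\Delta a_i^\top P_i^{-1}\Delta a_i}{D^2}\Big)\Big(1+\frac{\Delta b_i^\top Q_i^{-1}\Delta b_i}{D^2}\Big)\ge2,
$$

because the fractions sum to $1$. By (6) and the arithmetic–geometric mean inequality,

$$
2^F\le\Phi\le\Big(\frac{\eta}{\mu n\tau}\Big)^{2n}=\Big(\frac{200\cdot2^S}{\mu^2}\Big)^{2n}.
$$

This is the second bound in (4).

So there are $O(n\ell)$ passes up to the $S$-th acceptance. Each has $N=O(\sqrt{n\ell}\,\log(2n\ell))$, and by (8) each takes $O(N\ell)$ iterations. ∎

## 4. Linear convergence

Algorithm A waits for long directions to appear in the iterates. Algorithm B looks for them by restarting from displaced anchors. This costs more per round, but each round halves a squared distance to the solution. Nothing in this section requires regularity of $h$.

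Put $\Lambda=25\sqrt n$. Let $K=1$ if $d=1$, and $K=15\,d\ln\Lambda$ otherwise. Put $N=300\Lambda^2\sqrt K$.

The state consists of a step size $\Gamma$, an anchor $(x,u)\in V\times V^\perp$ and a radius $\rho$. Initially $\Gamma=I$, $x=u=0$ and $\rho=\rho_0$.

> **One round of Algorithm B.** Scale by $\Gamma$, divide all vectors by $\rho$, and divide function values by $\rho^2$. In these coordinates $\Gamma=I$ and $\rho=1$.
>
> To *probe* a vector $w$, run $\mathrm{PR}(I,N;\,x+\Lambda\Pi w,\,u)$ until $\|e\|\le1$.
>
> 1. Probe $w=0$, and call the resulting graph point $(a^0,b^0)$.
> 2. For each block $i$, start with the $d_i\times d_i$ matrix $W_i=0$ and do the following.
>    - (a) Let $L_i\subseteq\mathbb R^{d_i}$ be the span of the eigenvectors of $W_i$ with eigenvalue at least $1$.
>    - (b) Probe both signs of each vector in an orthonormal basis of $L_i^\perp$, padded with zeros in the other blocks. For a probe $w$ with result $a'$, put $\alpha=a_i'-a_i^0$ and $\nu=\Lambda\langle w_i,\alpha\rangle$.
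>    - (c) If some probe has $\nu>1$, choose one, put $\xi=\Lambda\alpha/\nu$, add $\xi\xi^\top$ to $W_i$, and return to (a). Otherwise block $i$ is finished.
> 3. Let $L=\bigoplus_iL_i$. Let $G$ act as $16I$ on $L$ and as $I/16$ on $L^\perp$. The new anchor is the $\|\cdot\|_G$-nearest point of $V\times V^\perp$ to $(a^0,b^0)$.
>
> In the original coordinates, the new step size is $\Gamma^{1/2}G\Gamma^{1/2}$ and the new radius is $\rho/\sqrt2$.

For $d=1$, each coordinate is probed twice. Its step size is multiplied by $16$ if it follows the anchor, and divided by $16$ if it does not.

**Proposition 6.** *Let $(x^*,u^*)$ be any KKT pair of norm at most $\rho_0$. Each round of Algorithm B takes $O(T)$ iterations, with $T$ as in Theorem 2. After $t$ rounds,*

$$
\|(x-x^*,\,u-u^*)\|_\Gamma^2\le2^{-t}\rho_0^2. \tag{9}
$$

*The graph point defined by $a=\operatorname{prox}_h^\Gamma(x+\Gamma u)$ and $a+\Gamma b=x+\Gamma u$ then satisfies*

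$$
0\le h(a)-h(x^*)-\langle u^*,a\rangle\le\langle a-x^*,\,b-u^*\rangle\le2^{-t}\rho_0^2/4. \tag{10}
$$

Thus the Lagrangian gap converges linearly on the original problem, without any perturbation.

*Proof.* We prove (9) by induction. Work in the scaled coordinates of one round and center at the KKT pair. The induction hypothesis is then $\|(x,u)\|\le1$.

**Step 1: estimates for one probe.** Write $z'=(x',u')$ and $c=(x,u)+e$, so that $\|c\|\le2$. Equation (2), for the displaced anchor, reads

$$
z'+N(q',p')=(\Lambda\Pi w,0)+c. \tag{11}
$$

By (3) and (1), the inner product of $z'$ with $(q',p')$ equals $\langle a',b'\rangle\ge0$. Taking norms in (11) gives

$$
\|(a',b')\|^2\le\|z'\|^2+N^2\|(p',q')\|^2\le(\Lambda\|w\|+2)^2. \tag{12}
$$

Put $s=\Lambda\langle w,x'\rangle$. Taking the inner product of (11) with $z'$ gives

$$
(\|z'\|-1)^2+N\langle a',b'\rangle\le s+1. \tag{13}
$$

In particular, $s\ge-1$ and $\|z'\|\le1+\sqrt{s+1}\le2+s/2$. The second component of (11) gives $N\|p'\|\le2+\|z'\|$.

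For $w=0$, estimates (12) and (13) become

$$
\|(a^0,b^0)\|\le2,\qquad N\|(p^0,q^0)\|\le2,\qquad N\langle a^0,b^0\rangle\le1. \tag{14}
$$

Now let $w$ be a unit vector in block $i$. By (12), $\Lambda\|p'\|\le\Lambda(\Lambda+2)/N\le1$. Therefore

$$
\big|s-\nu-\Lambda\langle w,a^0\rangle\big|\le1. \tag{15}
$$

**Step 2: a small response bounds the primal error.** If $\nu\le1$, then (15) and $s\ge-1$ give $\Lambda\langle w,a^0\rangle\ge-3$. When a block is finished, this holds for both signs of an orthonormal basis of $L_i^\perp$. Writing subscripts for orthogonal components, we obtain

$$
\|a^0_{L^\perp}\|^2\le9n/\Lambda^2=0.0144. \tag{16}
$$

**Step 3: a large response bounds the dual error.** We have $\langle a',b^0\rangle=\langle p',b^0\rangle+\langle x',q^0\rangle$. By Step 1,

$$
N|\langle a',b^0\rangle|\le2(2+\|z'\|)+2\|z'\|\le2s+12 .
$$

By (1), (13) and (14), $Nh(a')\le s+1$ and $Nh^*(b^0)\le1$. Lemma 4 now gives $N|\langle a_i',b_i^0\rangle|\le4s+16$. Also $0\le N\langle a_i^0,b_i^0\rangle\le1$.

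If $\nu>1$, these bounds and (15) give

$$
N|\langle\alpha,b_i^0\rangle|\le4s+17\le\nu\,\big(25+4\Lambda\|a_i^0\|\big).
$$

Thus every vector $\xi$ used to update $W_i$ satisfies

$$
|\langle\xi,b_i^0\rangle|\le\frac\Lambda N\big(25+4\Lambda\|a_i^0\|\big). \tag{17}
$$

**Step 4: each block has at most $K$ updates.** At an update, $\langle w_i,\xi\rangle=1$ and $w_i^\top W_iw_i<1$. If $d=1$, the first update makes $W_i=1$, and the block is finished.

In general, Cauchy–Schwarz gives $\xi^\top(I+W_i)^{-1}\xi\ge\frac12$. So each update multiplies $\det(I+W_i)$ by at least $\frac32$. By (12) and (14), $\|\xi\|\le\Lambda(\Lambda+4)\le2\Lambda^2$. After $k$ updates, with $\theta=k/d_i$, comparison of determinant and trace gives

$$
(3/2)^\theta\le1+4\theta\Lambda^4 .
$$

Since $\Lambda\ge25$, this inequality fails at $\theta=15\ln\Lambda$. It also fails for all larger $\theta$, because $((3/2)^\theta-1)/\theta$ is increasing. Hence $k\le K$.

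**Step 5: contraction.** By the definition of $L_i$, (17), Minkowski's inequality and (14),

$$
\|b^0_L\|^2\le\sum_i(b_i^0)^\top W_i\,b_i^0\le\frac{K\Lambda^2}{N^2}\big(25\sqrt n+8\Lambda\big)^2=\frac{81K\Lambda^4}{N^2}=0.0009 .
$$

Together with (14) and (16), this gives

$$
\|(a^0,b^0)\|_G^2\le\frac{\|(a^0,b^0)\|^2}{16}+16\big(\|a^0_{L^\perp}\|^2+\|b^0_L\|^2\big)\le\frac14+16\cdot0.0153<\frac12 .
$$

Projecting onto $V\times V^\perp$ in the norm $\|\cdot\|_G$ does not increase that norm. This proves (9).

**Step 6: cost and gap.** A round has at most $1+2n(K+1)$ probes. Apply Lemma 3 with the KKT pair as the graph point. Each probe then takes $O(N\log(N(\Lambda+1)))=O(N\log(2n))$ iterations. The total is $O(n^2K^{3/2}\log(2n))=O(T)$.

The first two inequalities in (10) follow from (1). For the last, center and scale by the final $\Gamma$. Then

$$
4\langle a,b\rangle\le\|a+b\|^2=\|x+u\|^2=\|(x,u)\|^2,
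$$

and (9) applies. ∎

## 5. Proofs of Theorems 1 and 2

Let $h$ be arbitrary, subject only to the existence of a KKT pair. Fix one, $(x^*,u^*)$, of norm $R$. Put $\delta=\varepsilon/10$ and define

$$
h^\delta(v)=\min_a\Big\{h(a)+\frac1{2\delta}\|v-a\|^2\Big\}+\frac\delta2\|v\|^2 .
$$

This function is block separable and $\delta$-strongly convex, and its gradient is $(\delta+1/\delta)$-Lipschitz. So it is $\mu$-regular with $\mu=\delta/2$. Its graph points $(\bar a,\bar b)$ correspond one-to-one to the graph points $(a,b)$ of $h$, through

$$
b=\bar b-\delta\bar a,\qquad a=\bar a-\delta b. \tag{18}
$$

The equation $\bar a+\Gamma\bar b=y$ is equivalent to

$$
a+\Gamma'b=(I+\delta\Gamma)^{-1}y,\qquad \Gamma'=\delta I+(I+\delta\Gamma)^{-1}\Gamma .
$$

Hence one proximal evaluation of $h^\delta$ costs one proximal evaluation of $h$.

Let $(\bar x,\bar u)$ be the unique KKT pair of $\min_V h^\delta$.

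**Lemma 7.** *We have $\|(\bar x,\bar u)\|\le2R$. If a graph point $(\bar a,\bar b)$ of $h^\delta$ is within distance $\delta R$ of $(\bar x,\bar u)$, then (18) gives an $\varepsilon$-solution of (P).*

*Proof.* Put $b^\circ=\bar u-\delta\bar x$, so that $b^\circ\in\partial h(\bar x-\delta b^\circ)$. Monotonicity of $\partial h$ and $\langle\bar x-x^*,\bar u-u^*\rangle=0$ give

$$
0\le\langle\bar x-\delta b^\circ-x^*,\,b^\circ-u^*\rangle=-\delta\langle\bar x-x^*,\bar x\rangle-\delta\langle b^\circ,b^\circ-u^*\rangle .
$$

Hence $\|(\bar x,b^\circ)\|\le R$, and so $\|(\bar x,\bar u)\|\le2R$.

For the second claim, (18) gives $\|b-b^\circ\|\le2\delta R$. Since $\delta\le1/20$, it follows that

$$
\|b\|\le1.1R,\qquad\|b-\bar u\|\le3\delta R,\qquad\|a-\bar x\|\le3\delta R .
$$

This bounds the distances of $a$ to $V$ and of $b$ to $V^\perp$. For the objective, the subgradient inequalities give

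$$
h(a)-h(x^*)\ge\langle u^*,a-x^*\rangle=\langle u^*,a-\bar x\rangle\ge-3\delta R^2
$$

and

$$
h(a)-h(x^*)\le\langle b,a-x^*\rangle=\langle b,a-\bar x\rangle+\langle b-\bar u,\bar x-x^*\rangle\le9.3\,\delta R^2 .
$$

Both bounds are within $\varepsilon R^2$. ∎

**The initial scale.** Let $a_0=\operatorname{prox}^I_{h^\delta}(0)$, $b_0=-a_0$ and $r=\|(a_0,b_0)\|$. We claim that

$$
r\le4R,\qquad\|(\bar x,\bar u)\|\le4r/\mu. \tag{19}
$$

Put $E=\|(a_0-\bar x,\,b_0-\bar u)\|$. By monotonicity, $E\le\|a_0+b_0-\bar x-\bar u\|=\|(\bar x,\bar u)\|$. With Lemma 7, this gives the first bound.

By $\mu$-regularity and $\langle\bar x,\bar u\rangle=0$,

$$
\tfrac\mu2E^2\le\langle a_0-\bar x,\,b_0-\bar u\rangle
=\langle a_0,b_0-\bar u\rangle+\langle a_0-\bar x,b_0\rangle-\langle a_0,b_0\rangle\le rE+\tfrac12r^2 .
$$

So $E\le3r/\mu$, which gives the second bound. If $r=0$, the origin is a KKT pair of (P) and we are done. Assume $r>0$.

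**Proof of Theorem 1.** Run Algorithm A on $h^\delta$ until

$$
S=\big\lceil\log_2(25600\,n/\delta^4)\big\rceil .
$$

By (4) and (19), its graph point is within $\delta R$ of $(\bar x,\bar u)$. Lemma 7 converts it into an $\varepsilon$-solution. Since $S+\log_2(2n/\mu)=O(\log(2n/\varepsilon))$, Proposition 5 gives the iteration bound. The step size changes only at rejections, and (4) bounds their number. ∎

**Proof of Theorem 2.** Run Algorithm B on $h^\delta$ with $\rho_0=4r/\mu$, which is a valid radius by (19). Stop after

$$
t=\big\lceil\log_2(1024/\delta^5)\big\rceil
$$

rounds. By (10), $\mu$-regularity and (19), the final graph point satisfies

$$
\|(\bar a-\bar x,\,\bar b-\bar u)\|^2\le\frac{2^{-t}\rho_0^2}{2\mu}\le\frac{128\cdot2^{-t}R^2}{\mu^3}\le\delta^2R^2 .
$$

Lemma 7 converts it into an $\varepsilon$-solution. There are $t=O(\log(1/\varepsilon))$ rounds. Each takes $O(T)$ iterations and changes the step size once. ∎

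Neither stopping rule uses $R$. The accuracy need not be fixed in advance either. Running the second method for $\varepsilon=2^{-1},2^{-2},2^{-4},\dots$ in turn changes the total cost by only a constant factor. This gives one parameter-free method whose residuals and objective error converge linearly on every instance of (P) with a KKT pair, at a rate depending only on $n$ and $d$.
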